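\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setenumerate{label={\rm(\alph{*})}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathsf P}
\newcommand{\fint}{{-}\mkern-19mu\int}

\title{The Caffarelli--Kohn--Nirenberg theorem\\ for power law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider unsteady three-dimensional flows of incompressible fluids whose stress grows like the power $p-1$ of the shear rate, with $\frac95\le p\le\frac{11}5$. This is the whole range in which the energy flux is integrable and the energy is not subcritical. We show that every suitable weak solution is bounded and H\"older continuous in space outside a closed set whose parabolic Hausdorff measure of dimension $\frac{11-5p}{3-p}$ vanishes. This is the dimension dictated by scaling, and for $p=2$ it is that of Caffarelli, Kohn and Nirenberg. Degenerate laws and yield stress fluids are included, and no integrability of the pressure is assumed. As an application, for $p>\frac95$ the weak solutions obtained by solenoidal Lipschitz truncation are partially regular, in any bounded domain. For non-degenerate laws we also show that the velocity gradient is H\"older continuous in space on an open set of full measure.
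\end{abstract}

\section{Introduction}

Partial regularity theory confines the singularities of a weak solution to a small closed set. For the three-dimensional Navier--Stokes equations it was begun by Scheffer \cite{Sch}. Caffarelli, Kohn and Nirenberg \cite{CKN} proved that a weak solution which obeys the local energy inequality is locally bounded outside a set of zero one-dimensional parabolic Hausdorff measure. Proofs by compactness were given in \cite{Lin,LS}. That singular points can occur under a smooth force was announced by OpenAI in September 2026; see \cite{LR}.

Our subject is the same question for fluids with shear dependent viscosity. The velocity $v$ and the pressure $\pi$ satisfy
\begin{equation}\label{eq:ns}
\partial_tv+(v\cdot\nabla)v-\Div S+\nabla\pi=f,\qquad \Div v=0
\end{equation}
in $Q=(0,T)\times\Omega$ with $\Omega\subset\R^3$. The standard relation between the stress $S$ and the symmetric gradient $\ep(v)$ is
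\begin{equation}\label{eq:law}
S=S_\kappa(\ep(v)),\qquad S_\kappa(A):=(\kappa+|A|)^{p-2}A,\qquad\kappa\ge0 .
\end{equation}
Existence of weak solutions is classical for $p\ge\frac{11}5$ \cite{Lad,Lio}. Diening, R\r{u}\v{z}i\v{c}ka and Wolf \cite{DRW} reached $p>\frac65$. Breit, Diening and Schwarzacher \cite{BDS} then removed the pressure from that proof by means of a solenoidal Lipschitz truncation.

Much less is known about the regularity of these solutions. For $p\ge\frac{11}5$ there are global strong solutions in the periodic case \cite{MNRR}; for local results above $\frac{11}5$ see \cite{BKLW}. For $p<\frac{11}5$ the energy is supercritical, as it is for Navier--Stokes, so a theorem of the type in \cite{CKN} is the natural goal. Seregin \cite{Se1,Se2} proved partial regularity under structural assumptions on the dissipative potential, with a singular set of dimension at most three. Guo and Zhu \cite{GZ} treat shear thickening fluids and arrive at the dimension $5-2p$. Chen, Li and Shi \cite{CLS} consider a shear thinning law which keeps a Newtonian part. We know of no earlier bound at the natural scaling for $p\ne2$, and of no earlier bound on the singular set for \eqref{eq:law} with $p<2$. The obstacle is the principal part. In \cite{CKN} it is the heat operator. Here it is the nonlinear $p$-Stokes system, for which the literature has no counterpart of the linear theory in three dimensions; see the discussion in \cite{CGPS}.

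The goal of this paper is to close this gap. Put
\[
\alpha:=\frac{p-1}{3-p},\qquad\beta:=\frac2{3-p},\qquad s:=3-2\alpha=\frac{11-5p}{3-p}.
\]
For $\kappa=0$ the equations are invariant under $v\mapsto r^\alpha v(r^\beta t,rx)$, and the energy has dimension $s$. Let $\mathcal P^s$ be the Hausdorff measure built from the cylinders
\[
C_r(z_0):=(t_0-r^\beta,t_0+r^\beta)\times B_r(x_0),\qquad z_0=(t_0,x_0),
\]
with gauge $r^s$. Instead of \eqref{eq:law} we only assume that for every $\delta>0$ there is $K_\delta$ with
\begin{equation}\label{eq:asym}
|S-S_0(\ep(v))|\le\delta|\ep(v)|^{p-1}+K_\delta\qquad\text{a.e.}
\end{equation}
This holds for \eqref{eq:law}, for Bingham, Casson and Herschel--Bulkley fluids, and for laws which are not monotone at bounded shear rates. Let $\frac95\le p\le\frac{11}5$ and let $f$ be bounded. Roughly speaking we prove the following (the precise statements are Theorems~\ref{thm:main}, \ref{thm:app} and~\ref{thm:grad}).
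\begin{enumerate}
\item Every suitable weak solution is locally bounded and H\"older continuous in space outside a relatively closed set $\Sigma\subset Q$ with $\mathcal P^s(\Sigma)=0$. The set of singular times is $\mathcal H^{(11-5p)/2}$-null.
\item For \eqref{eq:law} with $p>\frac95$, the solutions constructed in \cite{BDS} are suitable, for all finite energy data in any bounded domain.
\item For \eqref{eq:law} with $\kappa>0$, the gradient $\nabla v$ is H\"older continuous in space on an open set of full measure.
\end{enumerate}
The dimension $s$ equals $1$ at $p=2$ and $0$ at $p=\frac{11}5$, and $s<5-2p$ for $p>2$. Below $p=\frac95$ the energy bounds no longer make $|v|^3$ integrable, so the local energy inequality loses its meaning.

We now describe the proof and its difficulties. We rescale so that the Reynolds number tends to zero. For $p\neq 2$ the cylinders must then be adapted to the amplitude of the solution, as in DiBenedetto's intrinsic geometry \cite{DiB}, and the limit equation is still nonlinear. We do not need its full regularity. Following L.~Simon's method \cite{Sim}, it is enough to prove a Liouville theorem for ancient solutions of slow growth.

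Differentiating in space gives only $v\in L^\infty(W^{1,2})$, which is half a derivative short of boundedness. So we have to take differences in time; iterations of such differences appear in \cite{BEKP,FS}. Here the pressure interferes. A local solution contains a harmonic part with no regularity in time, and for $p\ne2$ this part enters the viscosity. We therefore control many scales at once. In the limit the harmonic part can then be written as a sum over all larger scales, and each summand is differentiable in time. To separate the harmonic part we use Wolf's local pressure projection \cite{Wo1,Wo2}.

Section~\ref{sec:vel} contains the estimate of the singular set. In Section~\ref{sec:app} we apply it to the solutions of \cite{BDS}. Section~\ref{sec:grad} treats the gradient.

\section{Partial regularity -- the velocity}\label{sec:vel}

Throughout, $\frac95\le p\le\frac{11}5$. Suprema in time are essential suprema, $(g)_B$ is the spatial mean over $B$, and $(\Div G)_i=\partial_jG_{ij}$.

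A bounded force can be absorbed in the stress. Indeed, let $g$ solve $\Delta g=f\chi_\Omega$ by the Newtonian potential, with $\Omega$ bounded. Then $f=\Div G_f$ for the bounded symmetric field $G_f:=2\ep(g)-(\Div g)I$, and $S+G_f$ again satisfies \eqref{eq:asym}. So in this section $f=0$.

Since we shall rescale, we put a Reynolds number $R\ge0$ in front of the convective term. A \emph{weak solution} on $I\times\Omega$ consists of a solenoidal $v\in L^\infty(I;L^2)\cap L^p(I;W^{1,p})$ and a symmetric $S\in L^{p'}$ with
\[
\iint v\cdot\partial_t\varphi+(R\,v\otimes v-S):\nabla\varphi=0\qquad\text{for all solenoidal }\varphi\in C_0^\infty(I\times\Omega).
\]
By interpolation, $v\in L^{5p/3}(I\times B)\subset L^3(I\times B)$ for every ball $B\subset\Omega$.

We use three standard facts. First, if $u\in L^\infty(L^2)\cap L^q(W^{1,q})$ and $\partial_tu=\Div G$ with $G\in L^{q'}$, then mollification in space gives
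\begin{equation}\label{eq:id}
\partial_t\tfrac12|u|^2=\Div(G^Tu)-G:\nabla u .
\end{equation}
Second, for matrix fields $A,A'$ let $X=\int(S_0(A)-S_0(A')):(A-A')$ and $M=\int|A|^p+|A'|^p$. The usual pointwise inequalities for $S_0$ and H\"older's inequality yield
\begin{equation}\label{eq:mon}
\|A-A'\|_p\le cX^aM^{\frac1p-a},\qquad \|S_0(A)-S_0(A')\|_{p'}\le cX^bM^{\frac1{p'}-b},
\end{equation}
where $a:=1/\max\{p,2\}$ and $b:=1/\max\{p',2\}$.

Third, let $B$ be a ball and let $\PP_Bg$ be the mean free pressure $P$ in the Stokes problem $-\Delta y+\nabla P=g$, $\Div y=0$, $y|_{\partial B}=0$. Then $\PP_B:W^{k,q}(B)\to W^{k+1,q}(B)$ is bounded for $k\ge-1$ and $1<q<\infty$ \cite[Theorem IV.6.1]{Gal}. We have $\nabla\PP_Bg=g$ if $g$ is a gradient, and $\PP_Bg$ is harmonic if $\Div g=0$.

A \emph{splitting} of a weak solution on $I\times B$ is a triple $(u,h,\pi)$ such that $v=u+h$, the field $h\in L^\infty(I;L^2(B))$ is the gradient of a harmonic function, $\pi\in L^{3/2}(I\times B)$, and
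\begin{equation}\label{eq:split}
\partial_tu+R(v\cdot\nabla)v-\Div S+\nabla\pi=0
\end{equation}
in the sense of distributions. The following splitting is due to Wolf \cite{Wo2}. We call it \emph{canonical}.

\begin{lemma}\label{lem:can}
Let $B$ have radius $\rho$, and let $w=v-(v)_B$. Then
\[
h=\nabla\PP_Bv,\qquad u=v-h=w-\nabla\PP_Bw,\qquad\pi=\PP_B\Div(S-R\,w\otimes v)
\]
is a splitting. For $1<q<\infty$, $\theta<1$ and $k\ge1$ we have, at a.e.\ time,
\begin{gather*}
\|u\|_q\le c\|w\|_q,\qquad\|\nabla u\|_p\le c\|\nabla v\|_p,\qquad\|\PP_B\Div G\|_q\le c\|G\|_q,\\
\sup_{\theta B}|h|^2\le c\fint_B|v|^2,\qquad\sup_{\theta B}|\nabla^kh|^2\le c\rho^{-2k}\fint_B|w|^2,
\end{gather*}
with constants independent of $\rho$.
\end{lemma}

\begin{proof}
Let $G=S-R\,w\otimes v$ and $\eta\in C_0^\infty(I)$. The functional $g=\int_I(\eta'v+\eta\Div G)\,dt$ lies in $W^{-1,3/2}(B)$ and vanishes on solenoidal fields. So it is a gradient, and $g=\nabla\PP_Bg$. This is \eqref{eq:split}. The estimates follow from the bounds for $\PP_B$, scaling, and interior estimates for harmonic functions.
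\end{proof}

\begin{lemma}\label{lem:indep}
The distribution
\[
\mathcal D:=\partial_t\tfrac12|u|^2+\Div\big(\tfrac R2|u|^2v+\pi u-Su\big)+S:\ep(u)+R\,u\cdot(v\cdot\nabla)h
\]
does not depend on the splitting.
\end{lemma}

\begin{proof}
Let $(u',h',\pi')$ be a second splitting and $g=u'-u=h-h'$. Then $\partial_tg=\nabla(\pi-\pi')$. Hence $\pi-\pi'$ is harmonic, and locally $g\in W^{1,3/2}(I;C^1)$. We may therefore multiply \eqref{eq:split} by $g$, and we obtain
\begin{align*}
\partial_t\tfrac12(|u'|^2-|u|^2)&=-R\,g\cdot(v\cdot\nabla)v+\Div\big(Sg-\pi g+(\pi-\pi')u'\big)-S:\ep(g),\\
\Div\big(\tfrac12(|u'|^2-|u|^2)v\big)&=g\cdot(v\cdot\nabla)u+u'\cdot(v\cdot\nabla)g,\\
u'\cdot(v\cdot\nabla)h'-u\cdot(v\cdot\nabla)h&=g\cdot(v\cdot\nabla)h-u'\cdot(v\cdot\nabla)g .
\end{align*}
Inserting these identities into $\mathcal D'-\mathcal D$, all terms cancel.
\end{proof}

We call a weak solution \emph{suitable} if $\mathcal D\le0$. If there is a pressure in $L^{3/2}$, we may take $h=0$, and this is the usual local energy inequality. Let $\phi\ge0$ be smooth and vanish near the bottom and the lateral boundary of $I\times B$. Then a suitable solution satisfies, for every splitting and a.e.\ $t$,
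\begin{multline}\label{eq:lei}
\frac12\int_B(|u|^2\phi)(t)+\int^t\!\!\int_B\phi\,S:\ep(u)\\
\le\int^t\!\!\int_B\tfrac12|u|^2(\partial_t\phi+Rv\cdot\nabla\phi)+(\pi u-Su)\cdot\nabla\phi-R\phi\,u\cdot(v\cdot\nabla)h .
\end{multline}

We next introduce the scaling which belongs to H\"older continuity. Fix
\[
\gamma:=\tfrac1{20},\qquad\nu:=p+\gamma(2-p),\qquad I_\rho:=(-\rho^\nu,0),\qquad Q_\rho:=I_\rho\times B_\rho(0),
\]
and define
\[
Y(\rho):=\rho^{-2\gamma}\sup_{I_\rho}\fint_{B_\rho}|v-(v)_{B_\rho}|^2+\rho^{(1-\gamma)p}\fint_{Q_\rho}|\nabla v|^p .
\]
The pair
\begin{equation}\label{eq:scal}
v_\rho(t,x)=\rho^{-\gamma}v(\rho^\nu t,\rho x),\qquad S_\rho(t,x)=\rho^{(1-\gamma)(p-1)}S(\rho^\nu t,\rho x)
\end{equation}
is a solution with Reynolds number $\rho^{\nu-1+\gamma}R$. This scaling preserves suitability and the relation $S=S_0(\ep(v))$, and it turns $Y(\cdot)$ into $Y(\rho\,\cdot)$. Note that $Y(\rho)\le1$ implies $\int_{Q_\rho}|\nabla v|^p\le c\rho^{3+2\gamma}$.

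Let $\mathcal E$ be the set of all $w$ on $(-\infty,0)\times\R^3$ such that $(w,S_0(\ep(w)))$ is a weak solution with $R=0$ on every $Q_L$, and $Y(2^j)\le1$ for all $j\ge0$. If $w\in\mathcal E$, then $w_2\in\mathcal E$. We want to show that the elements of $\mathcal E$ are constant in space. In the next three lemmas $D=\ep(w)$ and $S=S_0(D)$, the triple $(u,h,\pi)$ is the canonical splitting on $B_1$, and $d_\tau g(t)=g(t)-g(t-\tau)$ with $0<\tau\le1$. All constants are uniform in $w\in\mathcal E$.

\begin{lemma}\label{lem:harm}
For $T>0$ and $\rho<1$ we have $\|d_\tau\nabla h\|_{L^p((-T,0)\times B_\rho)}\le c(T,\rho)\,\tau^{\min\{1,2/p\}}$.
\end{lemma}

\begin{proof}
For $L=2^j$ let $(u^L,h^L,\pi^L)$ be the canonical splitting on $B_L$. On $B_L$ we have $\partial_t(h^{2L}-h^L)=\nabla(\pi^{2L}-\pi^L)$, and $\pi^{2L}-\pi^L$ is harmonic. Hence
\[
\|\partial_t\nabla(h^{2L}-h^L)\|_{L^{p'}(-T-1,0;L^\infty(B_\rho))}\le cL^{-2-\frac3{p'}}\|S\|_{L^{p'}((-T-1,0)\times B_{2L})}\le cL^{-2+\frac{2\gamma}{p'}} .
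\]
The right-hand side is summable over $j\ge0$. By Lemma~\ref{lem:can}, $|\nabla h^L|\le cL^{\gamma-1}\to0$ on $(-T-1,0)\times B_1$. So the sum telescopes, and $\partial_t\nabla h$ is bounded in $L^{p'}(-T-1,0;L^\infty(B_\rho))$. The claim follows from Young's convolution inequality in time.
\end{proof}

\begin{lemma}\label{lem:time}
There is $\lambda>(3+2\gamma)/\nu$ such that $\int_{Q_1}d_\tau S:d_\tau D\le c\tau^\lambda$.
\end{lemma}

\begin{proof}
Call $\lambda\in[0,2]$ and $\sigma\in[0,1)$ admissible if, for all $T>0$ and $\rho<1$,
\[
\int_{-T}^0\int_{B_1}d_\tau S:d_\tau D\le c(T)\tau^\lambda,\qquad\text{respectively}\qquad\|d_\tau u\|_{L^2((-T,0)\times B_\rho)}\le c(T,\rho)\tau^\sigma .
\]
Both $\lambda=0$ and $\sigma=0$ are admissible. Let $\lambda,\sigma$ be admissible. By \eqref{eq:mon} and Lemma~\ref{lem:can}, on $(-T,0)\times B_1$,
\begin{equation}\label{eq:t1}
\|d_\tau S\|_{p'}+\|d_\tau\pi\|_{p'}\le c\tau^{b\lambda},\qquad\|d_\tau D\|_p\le c\tau^{a\lambda}.
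\end{equation}
Put $\mu=1$ if $p\le2$ and $\mu=\frac45$ if $p>2$. Then, on $(-T,0)\times B_\rho$,
\begin{equation}\label{eq:t2}
\|d_\tau u\|_p+\|d_\tau\nabla h\|_p\le c\tau^{\mu\sigma}.
\end{equation}
For $h$ this is Lemma~\ref{lem:harm}. For $u$ and $p>2$ we interpolate between $L^2$ and $L^{5p/3}$; the weight of $L^2$ is $\frac4{5p-6}\ge\frac45$.

We apply \eqref{eq:id} to $\partial_td_\tau u=\Div(d_\tau S-d_\tau\pi\,I)$ with a cut-off function, and we use $\ep(u)=D-\nabla h$. This gives
\[
\int_{-T}^0\int_{B_{1/2}}d_\tau S:d_\tau D\le c\|d_\tau u\|_2^2+c\tau^{b\lambda}\big(\|d_\tau u\|_p+\|d_\tau\nabla h\|_p\big)\le c\tau^{2\sigma}+c\tau^{b\lambda+\mu\sigma},
\]
with norms over $(-T-1,0)\times B_{3/4}$. Applied to $w_2$, the same estimate holds with $B_1$ on the left. Thus
\begin{equation}\label{eq:t3}
\min\{2\sigma,\ b\lambda+\mu\sigma\}\ \text{ is an admissible value of }\lambda .
\end{equation}

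Next, the second difference satisfies $d_\tau^2u(t)=\Div\int_{t-\tau}^t(d_\tau S-d_\tau\pi\,I)$. We multiply by $\eta\,d_\tau^2u$, where $\eta\in C_0^\infty(B_1)$ is non-negative and equals $1$ on $B_\rho$. As $d_\tau S$ is symmetric and $u$ is solenoidal, \eqref{eq:t1} and \eqref{eq:t2} yield
\[
\|d_\tau^2u\|^2_{L^2((-T,0)\times B_\rho)}\le c\,\tau^{1+b\lambda+\min\{a\lambda,\mu\sigma\}} .
\]
We have $d_\tau=\frac12d_{2\tau}+\frac12d_\tau^2$. Iterating this identity, a bound $c\tau^{\sigma'}$ with $\sigma'<1$ passes from second to first differences. Therefore
\begin{equation}\label{eq:t4}
\text{every }\sigma'<1\text{ with }2\sigma'\le1+b\lambda+\min\{a\lambda,\mu\sigma\}\ \text{ is admissible.}
\end{equation}

Let $\lambda^*$ and $\sigma^*$ be the suprema of the admissible values. By \eqref{eq:t3}, $\lambda^*\ge\lambda_0\sigma^*$, where $\lambda_0=\mu/(1-b)$. That is, $\lambda_0=p$ for $p\le2$ and $\lambda_0=\frac85$ for $p>2$. In both cases $b\lambda_0\ge\frac45$ and $\min\{a\lambda_0,\mu\}\ge\frac8{11}$. So \eqref{eq:t4} gives $2\sigma^*\ge\min\{2,1+\frac32\sigma^*\}$, which forces $\sigma^*=1$. Hence $\lambda^*\ge\lambda_0$. Since $\nu\ge\min\{p,2\}$, we have $\lambda_0\nu\ge3.2>3+2\gamma$.
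\end{proof}

\begin{lemma}\label{lem:liou}
If $w\in\mathcal E$, then $\nabla w=0$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:time} to $w_L$ with $L=2^j$ and get
\[
\int_{Q_L}d_\tau S:d_\tau D\le cL^{3+2\gamma}(\tau L^{-\nu})^\lambda\longrightarrow0\qquad(L\to\infty).
\]
So $D$ does not depend on time, and $w(t)-w(t')$ is a rigid motion. Its growth is sublinear, so it is constant in space. Hence $\nabla w$ does not depend on time, and $\Div S=\nabla P$ on $\R^3$ for some $P\in L^{p'}_{\rm loc}$. Moreover $\int_{B_L}|\nabla w|^p\le c\,m(L)$, where $m(L):=L^{3-p+\gamma p}$.

For $|e|\le1$ let $d_eg=g(\cdot+e)-g$ and $X(L)=\int_{B_L}d_eS:d_eD$. On $B_{2L}$ we have $\|d_eP-(d_eP)_{B_{2L}}\|_{p'}\le c\|d_eS\|_{p'}$. We test $\Div d_eS=\nabla d_eP$ with $d_ew$ times a cut-off function and use \eqref{eq:mon}:
\[
X(L)\le\frac cL\|d_eS\|_{L^{p'}(B_{2L})}\|d_ew\|_{L^p(B_{2L})}\le\frac cL\,X(2L)^b\,m(L)^{1-b}.
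\]
We start from $X\le c\,m$ and apply this twice, which gives $X(L)\le c\,m(L)L^{-1-b}$. Since $3-p+\gamma p\le1.29<\frac{13}9\le1+b$, it follows that $X=0$. Thus $D$ is constant and $w$ is affine in $x$. As $\fint_{B_L}|\nabla w|^p\to0$, we conclude that $\nabla w=0$.
\end{proof}

The Liouville theorem lets us pass from many large scales to the next smaller one.

\begin{lemma}\label{lem:step}
There are $J\in\mathbb N$ and $\delta_0>0$, depending only on $p$, with the following property. Let $(v,S)$ be suitable on $Q_{2^J}$, and assume that $Y(2^j)\le1$ for $0\le j\le J$ and
\[
R\Big(1+\sup_{I_{2^J}}|(v)_{B_{2^J}}|\Big)\le\delta_0,\qquad|S-S_0(\ep(v))|\le\delta_0\big(1+|\ep(v)|^{p-1}\big).
\]
Then $Y(\frac12)\le1$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(v_m,S_m,R_m)$ for $J=m$ and $\delta_0=4^{-m}$. Let $w_m=v_m-(v_m)_{B_1}$, and let $L$ denote a fixed power of two. On $Q_L$ the sequence $w_m$ is bounded in $L^\infty(L^2)\cap L^p(W^{1,p})$, hence in $L^3$. The sequence $S_m$ is bounded in $L^{p'}$, and $S_m-S_0(\ep(v_m))\to0$ in $L^{p'}$. Comparing the means over consecutive balls, we find $|(v_m)_{B_L}-(v_m)_{B_{2^m}}|\le c2^{\gamma m}$ on $I_L$. Therefore
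\begin{equation}\label{eq:drift}
R_mv_m\to0\quad\text{in }L^3(Q_L).
\end{equation}

Let $(u_m,h_m,\pi_m)$ be the canonical splitting on $B_L$. By Lemma~\ref{lem:can},
\begin{equation}\label{eq:smallh}
|\nabla h_m|\le cL^{\gamma-1}\quad\text{on }I_L\times B_{L/2},
\end{equation}
with $c$ independent of $L$. Since $\partial_tu_m$ is bounded in $L^{3/2}(W^{-1,3/2})$, the Aubin--Lions lemma shows that $u_m$ is precompact in $L^2(Q_L)$. On $Q_\rho$ with $1\le\rho\le L/2$, the function $w_m$ differs from $u_m-(u_m)_{B_1}$ by at most $c\rho L^{\gamma-1}$. As $L$ is arbitrary, $w_m$ is precompact in $L^2(Q_\rho)$. So along a subsequence, for all $\rho$,
\[
w_m\to w\ \text{ in }L^q(Q_\rho)\ \text{ for }q<3,\qquad S_m\rightharpoonup\bar S\ \text{ in }L^{p'}(Q_\rho).
\]
By \eqref{eq:drift}, $(w,\bar S)$ is a weak solution with $R=0$. By lower semicontinuity it satisfies $Y(2^j)\le1$ for all $j\ge0$.

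Let $(u,h,\pi)$ be its canonical splitting on $B_L$. Then $u_m\to u$ in $L^q(Q_L)$ for $q<3$, and $\nabla h_m\to\nabla h$ in $L^p(I_L\times B_\rho)$ for $\rho<L$. Moreover $\pi_m-\PP_{B_L}\Div S_m\to0$ in $L^{3/2}$, and $\PP_{B_L}\Div S_m\rightharpoonup\pi$ in $L^{p'}$. In \eqref{eq:lei} all terms containing $R_m$ tend to zero, by \eqref{eq:drift} and the bound for $u_m$ in $L^3$. Thus for $0\le\phi\in C_0^\infty(Q_L)$
\[
\limsup_{m\to\infty}\iint\phi\,S_m:\ep(u_m)\le\iint\tfrac12|u|^2\partial_t\phi+(\pi u-\bar Su)\cdot\nabla\phi=\iint\phi\,\bar S:\ep(u),
\]
where the equality is \eqref{eq:id}. We add $\iint\phi S_m:\nabla h_m\to\iint\phi\bar S:\nabla h$ and obtain
\[
\limsup_{m\to\infty}\iint\phi\,\big(S_0(\ep(v_m))-S_0(\ep(w))\big):\big(\ep(v_m)-\ep(w)\big)\le0 .
\]
By \eqref{eq:mon}, $\bar S=S_0(\ep(w))$. Hence $w\in\mathcal E$, and $w=0$ by Lemma~\ref{lem:liou}.

In particular $u=0$ and $\nabla h=0$. Let $L\ge4$, and use \eqref{eq:lei} once more, now with $\phi=1$ on $Q_1$. The right-hand side and $\iint\phi|S_m||\nabla h_m|$ tend to zero, uniformly in the upper limit $t$. Consequently $\sup_{I_1}\|u_m\|_{L^2(B_1)}\to0$ and $\ep(v_m)\to0$ in $L^p(Q_1)$. By Korn's inequality $\nabla v_m\to0$ in $L^p(Q_1)$. With \eqref{eq:smallh} we arrive at $\limsup_mY_m(\frac12)\le cL^{2\gamma-2}$. For large $L$ this is a contradiction.
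\end{proof}

From now on $R=1$. A point is called \emph{regular} if $v\in L^\infty(I;C^{0,\gamma}(\bar B))$ for some open cylinder $I\times B$ containing it. The other points form the relatively closed \emph{singular set} $\Sigma$.

\begin{lemma}\label{lem:eps}
There is $\delta_1=\delta_1(p)>0$ such that the origin is regular for every suitable solution on $C_1(0)$ with
\[
\sup_{|t|<1}\int_{B_1}|v|^2+\int_{C_1(0)}|\nabla v|^p\le\delta_1,\qquad|S-S_0(\ep(v))|\le\delta_1|\ep(v)|^{p-1}+1 .
\]
\end{lemma}

\begin{proof}
For $z'\in(-\frac12,\frac12)\times B_{1/2}$ let $\tilde v(t,x)=v(z'+(r^pt,rx))$ and $\tilde S=r^{p-1}S(z'+(r^pt,rx))$. This is a suitable solution with $R=r^{p-1}$. It is defined on $Q_{2^J}$ if $r$ is small. Given $r$, we choose $\delta_1\le\delta_0$ so small that $\tilde v$ satisfies $|(\tilde v)_{B_{2^J}}|\le1$ and $Y(2^j)\le1$ for $0\le j\le J$.

Assume that $Y(2^j)\le1$ for $-k\le j\le J$, and put $\rho=2^{-k}$. Summing the differences of consecutive means, we get $|(\tilde v)_{B_{2^J\rho}}|\le c_J$ on $I_{2^J\rho}$, with $c_J$ independent of $k$. For the solution $\tilde v_\rho$ from \eqref{eq:scal}, the first quantity in the hypothesis of Lemma~\ref{lem:step} is therefore at most $r^{p-1}\rho^{\nu-1}(1+c_J)$. Also
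\[
|\tilde S_\rho-S_0(\ep(\tilde v_\rho))|\le\delta_1|\ep(\tilde v_\rho)|^{p-1}+r^{p-1}.
\]
We fix $r$ at the outset so that $r^{p-1}(1+c_J)\le\delta_0$. Then Lemma~\ref{lem:step} gives $Y(\rho/2)\le1$.

By induction $Y(2^j)\le1$ for all $j\le J$. We let $z'$ run through a countable dense set. For a.e.\ $|t|<\frac12$ it follows that $\fint_{B_\rho(x')}|v-(v)_{B_\rho(x')}|^2\le c\rho^{2\gamma}$ for all $x'\in B_{1/2}$ and all small $\rho$. Campanato's criterion concludes the proof.
\end{proof}

It remains to remove the kinetic energy from the hypothesis. Here we follow the scheme of \cite{CKN}. For a fixed point $z_0$ put
\[
A(r):=r^{-s}\sup_{|t-t_0|<r^\beta}\int_{B_r(x_0)}|v|^2,\qquad E(r):=r^{-s}\int_{C_r(z_0)}|\nabla v|^p .
\]

\begin{lemma}\label{lem:kin}
Let $(v,S)$ be suitable on $C_r(z_0)$ and satisfy \eqref{eq:asym}. If $e:=E(r)+(K_1r^{2\alpha})^{p'}\le1$, then for $\theta\le\frac14$
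\[
A(\theta r)\le c\,\theta^{2\alpha}A(r)+c\,\theta^{-3}e^{1/p}\big(1+A(r)\big).
\]
\end{lemma}

\begin{proof}
We pass to $r^\alpha v(z_0+(r^\beta t,rx))$, whose stress is $r^{2\alpha}S$. So we may assume $r=1$, $z_0=0$ and $\int_{C_1}|\nabla v|^p+|S|^{p'}\le ce$. Write $A=A(1)$ and $w=v-(v)_{B_1}$. We use \eqref{eq:lei} for the canonical splitting on $B_1$, with $\phi=1$ on $(-\frac12,1)\times B_{1/2}$.

The terms containing $S$ or $\PP_{B_1}\Div S$ are bounded by $ce$, because $\|u\|_{W^{1,p}}\le c\|\nabla v\|_p$. Since $W^{1,p}\subset L^2$, we have $\int\|u\|_2^2\,dt\le cA^{1/2}e^{1/p}$. By Lemma~\ref{lem:can} the remaining terms are bounded by $c\int\|w\|_3^2\|v\|_3\,dt$. Now
\[
\|v\|_3\le\|w\|_3+cA^{1/2},\qquad\|w\|_3\le c\|w\|_2^{2/5}\|\nabla v\|_{9/5}^{3/5}.
\]
As $p\ge\frac95$, these terms are at most $cA^{3/5}e^{9/(5p)}+cA^{9/10}e^{6/(5p)}$. Altogether
\[
\sup_{|t|<1/2}\int_{B_{1/2}}|u|^2\le c\,e^{1/p}(1+A).
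\]
Finally $|h|^2\le cA$ on $B_{1/2}$. Since $v=u+h$ and $3-s=2\alpha$, the claim follows.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\frac95\le p\le\frac{11}5$, and let $(v,S)$ be a suitable weak solution on $Q$ which satisfies \eqref{eq:asym}.
\begin{enumerate}
\item There is $\delta_2=\delta_2(p)>0$ such that $z_0\in Q$ is regular whenever
\[
\limsup_{r\to0}\ r^{-s}\int_{C_r(z_0)}|\nabla v|^p<\delta_2 .
\]
\item The singular set satisfies $\mathcal P^s(\Sigma)=0$, where $s=\frac{11-5p}{3-p}$. For $p=\frac{11}5$ it is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Fix $\theta$ with $c\theta^{2\alpha}\le\frac14$ in Lemma~\ref{lem:kin}. For all small $r$ we have $e\le\delta_2$. If $\delta_2$ is small, it follows that $A(\theta r)\le\frac12A(r)+c\delta_2^{1/p}$. By iteration there are arbitrarily small $r$ with $A(r)+E(r)\le c\delta_2^{1/p}\le\delta_1$. For such $r$ with $K_{\delta_1}r^{2\alpha}\le1$, Lemma~\ref{lem:eps} applies to $r^\alpha v(z_0+(r^\beta t,rx))$.

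(b) The cylinders $C_r$ are the balls of the metric $\max\{|t-t'|^{1/\beta},|x-x'|\}$. Let $V$ be open with $\Sigma\subset V\subset Q$. By (a), each point of $\Sigma$ is the centre of arbitrarily small cylinders $C_r\subset V$ with $\delta_2r^s\le2\int_{C_r}|\nabla v|^p$. Vitali's covering lemma gives $\mathcal P^s(\Sigma)\le c\int_V|\nabla v|^p$. Since $s<3+\beta$, the set $\Sigma$ is a Lebesgue null set. So $|V|$ can be taken arbitrarily small, and $\mathcal P^s(\Sigma)=0$. For $s=0$ the hypothesis of (a) holds at every point.
\end{proof}

\begin{corollary}\label{cor:times}
In the situation of Theorem~\ref{thm:main} the following holds.
\begin{enumerate}
\item The projection of $\Sigma$ to the time axis is $\mathcal H^{(11-5p)/2}$-null, and every time slice of $\Sigma$ is $\mathcal H^s$-null.
\item The local energy equality $\mathcal D=0$ holds on $Q\setminus\Sigma$.
\item If there is a pressure in $L^{3/2}_{\rm loc}$, then $v$ is locally H\"older continuous in space and time on $Q\setminus\Sigma$.
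\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from $s/\beta=(11-5p)/2$. Where $v$ is bounded, the canonical pressure lies in $L^{p'}$, so \eqref{eq:id} gives (b). In (c) we have $\partial_tv\in L^{3/2}(W^{-1,3/2})$ locally. Mollifying in space at scale $\rho$ gives $|v(t,x)-v(t',x)|\le c\rho^\gamma+c\rho^{-3}|t-t'|^{1/3}$, and we optimize in $\rho$.
\end{proof}

Without a hypothesis on the pressure, (c) is false. Indeed $v=g(t)e_1$ is a suitable solution for every bounded measurable $g$.

\section{Application to generalized Newtonian fluids}\label{sec:app}

We now show that the solutions of \cite{BDS} are suitable. For slip boundary conditions, where an integrable pressure exists, the local energy inequality is known; see \cite{BGMS}.

\begin{theorem}\label{thm:app}
Let $\frac95<p\le\frac{11}5$ and $\kappa\ge0$. Let $\Omega\subset\R^3$ be a bounded domain, $f\in L^\infty(Q)$, and let $v_0\in L^2(\Omega)$ be solenoidal. Then \eqref{eq:ns}, \eqref{eq:law} has a suitable weak solution
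\[
v\in L^\infty(0,T;L^2(\Omega))\cap L^p(0,T;W^{1,p}_{0,\Div}(\Omega))
\]
with initial value $v_0$. In particular, $v$ is locally bounded and H\"older continuous in space outside a relatively closed set $\Sigma\subset Q$ with $\mathcal P^s(\Sigma)=0$.
\end{theorem}

\begin{proof}
We use the following facts from the proof of \cite[Theorem 3.1]{BDS}. The auxiliary exponent there may be taken to be $q=3$, since $p>\frac95$. There are weak solutions $v_m\in L^3(0,T;W^{1,3}_{0,\Div})$ for the stress $S_\kappa(\ep(v_m))+\frac1m|\ep(v_m)|\ep(v_m)$. They are bounded in $L^\infty(L^2)\cap L^p(W^{1,p})$. Along a subsequence they converge to a weak solution $v$ with initial value $v_0$, and
\begin{gather*}
v_m\to v\ \text{ in }L^2(Q),\qquad S_\kappa(\ep(v_m))\rightharpoonup S_\kappa(\ep(v))\ \text{ in }L^{p'}(Q),\\
\tfrac1m|\ep(v_m)|^2\to0\ \text{ in }L^{3/2}(Q).
\end{gather*}
The identification of the weak limit of the stress is the step which uses the solenoidal Lipschitz truncation.

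Let $S_m$ be the full stress of $v_m$, with $G_f$ added, and let $S=S_\kappa(\ep(v))+G_f$. Then $S_m\rightharpoonup S$ in $L^{3/2}$. Fix a ball $B\subset\Omega$, and define $(u_m,h_m,\pi_m)$ and $(u,h,\pi)$ by the formulas of Lemma~\ref{lem:can}. We have $u_m\in L^3(W^{1,3})$, and $S_m$, $\pi_m$, $v_m\otimes v_m\in L^{3/2}$. So \eqref{eq:id} shows that the distribution $\mathcal D$ vanishes for each $v_m$.

Since $\frac{5p}3>3$, we have $v_m\to v$ in $L^3$. Hence $u_m\to u$ in $L^3$, $\nabla h_m\to\nabla h$ in $L^3$ away from $\partial B$, and $\pi_m\rightharpoonup\pi$ in $L^{3/2}$. After writing $\ep(u_m)=\ep(v_m)-\nabla h_m$, all terms of $\mathcal D$ converge except $S_m:\ep(v_m)$. For this one, the monotonicity of $S_\kappa$ gives
\[
\liminf_{m\to\infty}\iint\phi\,S_m:\ep(v_m)\ge\iint\phi\,S:\ep(v)\qquad\text{for all }0\le\phi\in C_0^\infty .
\]
Thus $\mathcal D\le0$ for $v$. As $S$ satisfies \eqref{eq:asym}, Theorem~\ref{thm:main} applies.
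\end{proof}

\begin{remark}
Theorem~\ref{thm:main} includes $p=\frac95$, but we do not prove that suitable solutions exist at this exponent. All results concern the interior of $Q$. We do not claim that the dimension $s$ is attained, and we have not optimized $\gamma$.
\end{remark}

\section{Partial regularity -- the gradient}\label{sec:grad}

In this section $\kappa>0$, and $v$ is a weak solution of \eqref{eq:ns}, \eqref{eq:law} with $v$ and $f$ bounded. By Theorem~\ref{thm:main} this is the situation near almost every point of a suitable solution. We use the classical linearization argument; for the Stokes setting compare \cite{Se1,Bre}. The harmonic part is handled as in Lemma~\ref{lem:step}.

Let $\mathcal L$ be the space of fields $\ell=\ell^0(t)+(\xi(t)+W)x$. Here $\ell^0$ and $\xi$ are bounded and measurable, $\xi(t)$ is symmetric and trace free, and $W$ is a constant skew matrix. Note that $\partial_t\ell$ is a gradient. Let $P_r=(t'-r^2,t')\times B_r(x')$ for a given point $(t',x')$, let $\psi(y)=(1+y)^{p-2}y^2$, and put
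\[
Z(r,\ell):=r^{-2}\sup_{(t'-r^2,t')}\fint_{B_r(x')}|v-\ell|^2+\fint_{P_r}\psi(|\ep(v-\ell)|).
\]

\begin{lemma}\label{lem:step2}
For every $K\ge1$ there are $J\in\mathbb N$ and $\delta_3>0$ with the following property. Let $|v|+|f|\le K$ on $P_{2^Jr}$, where $0<\lambda\le\delta_3$ and $r\le\delta_3\lambda$. Assume that for $0\le j\le J$ there is $\ell_j\in\mathcal L$ with $|\nabla\ell_j|\le K$ and $Z(2^jr,\ell_j)\le2^j\lambda^2$. Then $Z(\frac r2,\ell)\le\frac12\lambda^2$ for some $\ell\in\mathcal L$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $v_m,f_m,r_m,\lambda_m$ for $J=m$ and $\delta_3=4^{-m}$, centred at the origin. Let $\Pi$ be the orthogonal projection in $L^2(B_1)$ onto the fields $y+\xi x$, with $y\in\R^3$ and $\xi$ symmetric and trace free. Choose $\ell^m\in\mathcal L$, with the same skew part as $\ell_0$, such that
\[
w_m(t,x):=\frac{(v_m-\ell^m)(r_m^2t,r_mx)}{\lambda_mr_m}\qquad\text{satisfies}\qquad\Pi w_m(t)=0 .
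\]
After rescaling, $\nabla\ell_j$ and $\nabla\ell_{j+1}$ differ by at most $c2^{j/2}$ on $P_{2^j}$. Summing these differences and using $\Pi w_m=0$, we get for dyadic $1\le\rho\le L\le2^m$
\begin{equation}\label{eq:grow}
\sup_{-\rho^2<t<0}\fint_{B_L}|w_m|^2\le c\rho^5L^3,\qquad\int_{P_L}\psi_m(|\ep(w_m)|)\le c_L,
\end{equation}
where $\psi_m(y)=(1+\lambda_my)^{p-2}y^2$. In the same way $|\nabla\ell^m|\le K+c_L\lambda_m$ at the corresponding times.

Let $\xi_m(t)$ be the rescaled $\ep(\ell^m)$. Up to a gradient, $w_m$ solves
\[
\partial_tw_m+\Div(w_m\otimes V_m)-\Div T_m=g_m,\qquad T_m:=\frac{S_\kappa(\xi_m+\lambda_m\ep(w_m))-S_\kappa(\xi_m)}{\lambda_m}.
\]
Here $|V_m|\le Kr_m$ and $|g_m|\le c_Lr_m/\lambda_m$ on $P_L$, so both tend to zero uniformly. Since $\kappa>0$ and $\xi_m$ is bounded,
\begin{equation}\label{eq:T}
T_m:\ep(w_m)\ge c\,\psi_m(|\ep(w_m)|),\qquad|T_m|\le c(1+\lambda_m|\ep(w_m)|)^{p-2}|\ep(w_m)| .
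\end{equation}
Let $q=\min\{p,2\}$. By \eqref{eq:grow} and Korn's inequality, $w_m$ is bounded in $L^\infty(L^2)\cap L^q(W^{1,q})$ on $P_L$, hence in $L^3$. If $p\le2$, then $T_m$ is bounded in $L^2$. If $p>2$, put $\mu_m=\lambda_m^{(p-2)/p}$. Then $\mu_mw_m$ is bounded in $L^p(W^{1,p})$, and $T_m=T_m'+T_m''$ with $\|T_m'\|_2\le c_L$ and $\|T_m''\|_{p'}\le c_L\mu_m$.

Split $w_m=u_m+h_m$ on $B_L$ as in Lemma~\ref{lem:can}. Then $u_m$ is precompact in $L^2(P_L)$. Moreover $w_m=(1-\Pi)u_m+(1-\Pi)h_m$, and $1-\Pi$ annihilates the first order Taylor polynomial of $h_m$. By \eqref{eq:grow} and the bound for $\nabla^2h_m$,
\begin{equation}\label{eq:h2}
|(1-\Pi)h_m|\le c_\rho L^{-1/2}\qquad\text{on }P_\rho,\quad\rho\le L/2 .
\end{equation}
So along a subsequence $w_m\to w$ in $L^2(P_\rho)$ for every $\rho$.

Since $S_\kappa$ is $C^1$, the difference $T_m-DS_\kappa(\xi_m)\ep(w_m)$ tends to zero in measure. It is bounded in $L^{3/2}(P_L)$, so it tends to zero in $L^1(P_L)$. We may assume that $DS_\kappa(\xi_m(t))$ converges weakly$^*$ to a bounded, uniformly positive tensor $\mathcal A(t)$. These coefficients do not depend on $x$, so the strong convergence of $w_m$ gives
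\[
\partial_t\curl w=\curl\Div(\mathcal A(t)\ep(w))\qquad\text{on }(-\infty,0)\times\R^3 .
\]

Let $y$ be a spatial mollification of $w$, or a spatial derivative of one. We multiply its equation by $\zeta^2\curl y$, where $\zeta$ is a cut-off function. Using $\curl\curl y=-\Delta y$ and $|\nabla^2y|\le c|\nabla\ep(y)|$, we get
\[
\int_{P_L}|\nabla^2y|^2\le cL^{-2}\int_{P_{2L}}|\nabla y|^2 .
\]
We iterate this and let $L\to\infty$. By the polynomial bound \eqref{eq:grow}, all spatial derivatives of $w$ of high order vanish. By \eqref{eq:grow} again, $w(t)$ is affine. As $\Pi w=0$ and $\curl w$ is constant in time, $w=Wx$ with a constant skew matrix $W$.

We add $\lambda_mWx$ to $\ell^m$. This leaves $T_m$ unchanged and changes $g_m$ by $o(1)$, and now $w_m\to0$ in $L^2(P_L)$. Hence $u_m\to0$ in $L^2(P_L)$, and $\nabla h_m\to0$ in $L^3$ away from $\partial B_L$. If $p>2$, then also $\mu_mu_m\to0$ in $L^p(P_L)$, because $\mu_mw_m$ is bounded in $L^p(W^{1,p})$ and tends to zero in $L^\infty(L^2)$.

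Since $v_m$ is bounded, we may test the equation of $u_m$ with $\phi u_m$, where $\phi$ is a cut-off function equal to $1$ on $P_1$. The terms with $V_m$ or $g_m$ tend to zero, as $q'<3$. The integrals of $(|T_m|+|\PP_{B_L}\Div T_m|)|u_m|$ and of $\phi|T_m||\nabla h_m|$ tend to zero by the bounds on $T_m$. With \eqref{eq:T} we find
\[
\sup_{-1<t<0}\int_{B_1}|u_m|^2+\int_{P_1}\psi_m(|\ep(w_m)|)\to0 .
\]
Together with \eqref{eq:h2} this gives $\limsup_m\lambda_m^{-2}Z(r_m/2,\ell^m)\le c/L$. For large $L$ this is a contradiction.
\end{proof}

\begin{theorem}\label{thm:grad}
Let $\frac95\le p\le\frac{11}5$, $\kappa>0$ and $f\in L^\infty(Q)$. Let $v$ be a suitable weak solution of \eqref{eq:ns}, \eqref{eq:law}, for instance the one from Theorem~\ref{thm:app}. Then almost every point of $Q$ lies in an open cylinder $I\times B$ such that $v\in L^\infty(I;C^{1,1/2}(\bar B))$.
\end{theorem}

\begin{proof}
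By Theorem~\ref{thm:main} it suffices to work in a cylinder on which $v$ is bounded. There the canonical splitting satisfies $\partial_tu=\Div G$ with $G\in L^{p'}$. Consider a Lebesgue point of $\nabla u\in L^p$ and of $G\in L^{p'}$, with respect to standard parabolic cylinders. We may assume that it is the origin. Let
\[
y_r(t,x)=r^{-1}u(r^2t,rx)-\nabla u(0)x-c_r\qquad\text{on }(-2,2)\times B_2 .
\]
As $r\to0$ we have $\nabla y_r\to0$ in $L^p$, and $\partial_ty_r=\Div G_r$ with $G_r\to0$ in $L^{p'}$. Hence the time derivative of a smoothly weighted spatial mean of $y_r$ tends to zero in $L^{p'}$. For suitable constants $c_r$, Poincar\'e's inequality then gives $y_r\to0$ in $L^p(W^{1,p})$.

We apply \eqref{eq:id} with a spatial cut-off function, starting from a time in $(-2,-1)$ at which $\|y_r\|_{W^{1,p}}$ is small. It follows that $\sup_{|t|<1}\|y_r\|_{L^2(B_1)}\to0$. Put
\[
\ell=rc_r+\nabla u(0)x+h(t,0)+\nabla h(t,0)x\in\mathcal L .
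\]
Then $|\nabla\ell|\le K-1$ and $|v|+|f|\le K$ for some $K$ independent of $r$. On $(-r^2,r^2)\times B_r$ the two quantities which define $Z$ tend to zero as $r\to0$.

Take $J$ and $\delta_3$ from Lemma~\ref{lem:step2}. Fix a small $\lambda\le\delta_3$, and then a small $r$. The hypotheses of that lemma hold with the radius $r_0=2^{-J-1}r$ and with $\ell_j=\ell$, at every point $(t',x')\in(-\frac{r^2}4,\frac{r^2}4)\times B_{r/2}$. We apply the lemma repeatedly, with $2^{-k}r_0$ and $2^{-k/2}\lambda$. In the $k$-th step the gradient of the approximating field changes by at most $c2^{-k/2}\lambda$. So it remains bounded by $K$ if $\lambda$ is small, and the iteration never stops.

Thus for a.e.\ $t$ near $0$, all $x'$ near $0$ and all small $\rho$, there is an affine function $\ell$ with $\fint_{B_\rho(x')}|v(t)-\ell|^2\le c\rho^3$. Campanato's criterion gives the claim.
\end{proof}

\end{document}
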